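\documentclass[11pt]{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\argmin}{argmin}
\DeclareMathOperator{\into}{int}

\begin{document}

\begin{center}
{\LARGE Self-dual cones, length of descent curves\\[2mm] and optimal slope stability}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\noindent\textbf{Abstract.} In $\R^d$, the deviation between two convex functions is controlled linearly by the deviation between their slopes. We show that the best constant in this estimate is the maximal length of a normalized steepest descent curve, and that it is asymptotic to a positive multiple of $2^d$. This follows from two results which are exact in every dimension. First, a closed convex cone that contains its dual has solid angle at least $2^{-d}$, with equality only for orthants. This solves the spherical Blaschke--Lebesgue problem for the width $\pi/2$. Second, the length of a continuous self-contracted curve is at most $2^{d-1}$ times the first intrinsic volume of its convex hull, and this constant is optimal even for gradient curves of smooth strongly convex functions. The main tool is a monotonicity formula obtained from a Hamiltonian flow.

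\tableofcontents

\section{Introduction}

The theorem of Attouch \cite{A1977} describes epigraphical convergence of convex functions in terms of their subdifferentials. Daniilidis, Salas and Tapia-Garc\'ia \cite{DST} proved that in $\R^d$, when the limit is bounded from below, it suffices to know the slopes $s_f(x)=\dist(0,\partial f(x))$. Their theorem is a stable form of the determination results of \cite{BCD2018,PSV2021}. Its proof uses compactness of steepest descent curves, and its authors ask whether finite dimension is really needed. The dimension is also present in the quantitative counterpart of their result, which is due to Daniilidis and Drusvyatskiy.

\begin{theorem}[\cite{DD2023}, Theorem~3.1]\label{thm:DD}
There is a constant $K_d$ with the following property. Let $f,g:\R^d\to\R$ be convex, with $\argmin f\neq\emptyset$, and assume that $s_g\le s_f+\varepsilon$ for some $\varepsilon\geq0$. Then for every $x\in\R^d$
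\[
g(x)-f(x)\,\le\,K_d\,\varepsilon\,\dist(x,\argmin f)+\sup_{\argmin f}(g-f)^+ .
\]
\end{theorem}

Here $K_d$ is any bound for the length of a steepest descent curve which starts at distance one from the set of minimizers. To understand what the dimension costs in slope stability, one is therefore led to an older question:

\begin{center}
\textit{How long can a steepest descent curve of a convex function on $\R^d$ be}\,?
\end{center}

Manselli and Pucci \cite{MP1991} obtained the upper bound $2^{O(d\log d)}$ in 1991, while the examples of \cite{GBR2021} have length of order $\sqrt d$. In this work we prove that the answer is $(\lambda_\infty+o(1))\,2^d$ for some constant $\lambda_\infty\in(0,+\infty)$, and that the same quantity is the optimal constant of slope stability. To do so, we solve an extremal problem for convex cones.

\subsection{Basic setting and notation}

We work in the Euclidean space $\R^d$, $d\geq1$. We write $\overline B(x,r)$ for closed balls, $\Pi_K$ for the metric projection onto a closed convex set $K$, and $\mu$ for the standard Gaussian measure. The dual of a closed convex cone $C$ is
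\[
C^*=\{a\in\R^d:\ \langle a,x\rangle\ge0\ \text{ for all }x\in C\},
\]
and its \emph{solid angle} is $\mu(C)$, which is the proportion of the unit sphere covered by $C$. An \emph{orthant} is a cone generated by an orthonormal basis. For a nonempty bounded set $F$ we put
\begin{equation}\label{eq:V1}
V_1(F)=\sqrt{2\pi}\int_{\R^d}\,\sup_{y\in F}\,\langle z,y\rangle\,d\mu(z).
\end{equation}
This is the first intrinsic volume of the closed convex hull of $F$, a multiple of its mean width. It equals the length for a segment and half the perimeter for a planar convex body. It does not depend on the ambient space. It is monotone, additive under Minkowski sums and continuous for the Hausdorff distance, and it does not increase under orthogonal projections.

Let $f:\R^d\to\R\cup\{+\infty\}$ be proper, convex and lower semicontinuous. Its slope is $s_f(x)=\dist(0,\partial f(x))\in[0,+\infty]$. For $x\in\overline{\dom}\,f$, the \emph{steepest descent curve} $\gamma_x:[0,+\infty)\to\R^d$ is the unique solution of
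\[
\dot\gamma(t)\in-\partial f(\gamma(t))\quad\text{for a.e. }t>0,\qquad\gamma(0)=x.
\]
Along $\gamma_x$, the value of $f$ and the distance to any minimizer are nonincreasing. The \emph{proximal sequence} with step $\tau>0$ is given by $x_0=x$ and $x_i=(I+\tau\partial f)^{-1}(x_{i-1})$. It satisfies
\begin{equation}\label{eq:exp}
x_{\lfloor t/\tau\rfloor}\longrightarrow\gamma_x(t)\quad\text{as }\tau\to0,\qquad\text{for every }t\ge0.
\end{equation}
We refer to \cite{B1973} and \cite[Chapter~4]{AGS} for these facts. Writing $\ell$ for the length, we define $\Lambda_d$ as the least constant such that
\begin{equation}\label{eq:Lambda}
\ell(\gamma_x)\,\le\,\Lambda_d\,\dist(x,\argmin f)
\end{equation}
for every such $f$ with $\argmin f\ne\emptyset$ and every $x\in\overline{\dom}\,f$.

\subsection{Self-contracted curves and self-dual cones}

A map $\gamma$ from an interval to $\R^d$, continuous or not, is \emph{self-contracted} \cite{DLS2010} if
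\[
\|\gamma(t_2)-\gamma(t_3)\|\le\|\gamma(t_1)-\gamma(t_3)\|\qquad\text{whenever }t_1\le t_2\le t_3 .
\]
Self-contracted sequences are defined in the same way. The length of a sequence is the sum of the lengths of its steps, and $\ell(\gamma)$ is the supremum of the lengths of the sequences $\gamma(t_0),\dots,\gamma(t_N)$ with $t_0<\dots<t_N$. Steepest descent curves are self-contracted, because for a.e. $t\le t_3$
\[
\tfrac12\tfrac{d}{dt}\|\gamma(t)-\gamma(t_3)\|^2\le f(\gamma(t_3))-f(\gamma(t))\le0 .
\]

Bounded self-contracted curves have finite length, and $\Lambda_d<+\infty$, see \cite{MP1991,DDDL2015,LMV2015}. These works follow the mean width of the remaining part of the curve, a method introduced in \cite{MP1991} that we shall also use. In the plane it gives a sharp result: a continuous self-contracted curve is not longer than the perimeter of its convex hull \cite{MP1991,IKL1999}. In higher dimensions, the outcome depends on a lower bound for the solid angle of a cone $C$ with $C^*\subset C$.

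The self-dual cones ($C=C^*$) correspond to the spherical convex bodies of constant width $\pi/2$. Finding the smallest one is a case of the spherical Blaschke--Lebesgue problem, see Bezdek \cite{B2012}, and the natural candidate is the orthant. On the two-dimensional sphere the problem was solved by Leichtweiss \cite{L2005}. In high dimensions, the best estimate that we have found in the literature is $\mu(C)\ge(\xi-o(1))^d$ with $1/\xi\approx2.32$. It is proved by Hall, Prymak and Sujsuntinukul \cite{HPS2026}, who note that it had been announced by Nazarov.

We also recall informal reports by S.~Bubeck, on unpublished work involving O.~Angel, T.~Merch\'an and F.~Nazarov, of exponential bounds for the length of self-contracted curves, with base $2$ from below and base close to $2.3$ from above. We have not been able to consult a written account and we do not use these results. We claim no priority for the existence of curves of length about $2^d$, although we give a complete construction.

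\subsection{Our contribution}

Our first result solves the cone problem in all dimensions.

\begin{theorem}[smallest solid angle]\label{thm:cone}
Let $C\subset\R^d$ be a closed convex cone with $C^*\subset C$. Then
\[
\mu(C)\ge2^{-d},
\]
and equality holds if and only if $C$ is an orthant.
\end{theorem}

The second one extends the planar perimeter bound to every dimension, with the best constant.

\begin{theorem}[sharp length estimates]\label{thm:length}
Let $\gamma$ be a self-contracted curve in $\R^d$ with bounded image $\Gamma$.
\begin{enumerate}
\item[(i).] If $\gamma$ is continuous, then $\ell(\gamma)\le2^{d-1}\,V_1(\Gamma)$.
\item[(ii).] In all cases $\ell(\gamma)\le c_0\,2^d\diam\Gamma$, where $c_0$ is an absolute constant.
\end{enumerate}
Moreover, for every $d\geq1$, the supremum of $\ell(\gamma)/V_1(\Gamma)$ over the nonconstant steepest descent curves of $\mathcal C^\infty$ strongly convex functions on $\R^d$ equals $2^{d-1}$.
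\end{theorem}

Since $V_1(\Gamma)\ge\diam\Gamma$, estimate (ii) is optimal up to the value of $c_0$. The third result gives the optimal form of slope stability. As in the Attouch theorem, the constant of integration is fixed at a single point.

\begin{theorem}[optimal slope stability]\label{thm:slope}
Let $f,g:\R^d\to\R\cup\{+\infty\}$ be proper convex lower semicontinuous functions, let $\bar x\in\argmin f$ and let $\varepsilon,r>0$. If $s_g\le s_f+\varepsilon$ on $\overline B(\bar x,r)$, then
\begin{equation}\label{eq:stab}
g(x)-g(\bar x)\,\le\,f(x)-f(\bar x)+\Lambda_d\,\varepsilon\,\|x-\bar x\|\qquad\text{for all }x\in\overline B(\bar x,r).
\end{equation}
The constant $\Lambda_d$ cannot be lowered, even if $f$ and $g$ are $\mathcal C^\infty$, strongly convex, equal near $\bar x$ and satisfy $|s_f-s_g|\le\varepsilon$ on $\R^d$. The sequence $\{2^{-d}\Lambda_d\}_{d\geq1}$ is nondecreasing and converges to some $\lambda_\infty\in[\frac12,+\infty)$.
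\end{theorem}

Section~\ref{sec:easy} contains the easier part of the argument, namely that $\Lambda_d$ is the best constant in \eqref{eq:stab}. Section~\ref{sec:cone} is the core of the work and can be read on its own: it establishes the monotonicity formula and Theorem~\ref{thm:cone}. In Section~\ref{sec:length} we deduce the upper bounds for the length and construct long curves. The proofs of Theorems~\ref{thm:length} and~\ref{thm:slope} are completed in Section~\ref{sec:final}.

\section{From length estimates to slope stability}\label{sec:easy}

It is convenient to replace descent curves by polygons. A polygon $\cP=(x_0,\dots,x_N)$, $N\geq1$, with nonzero edges $e_i=x_i-x_{i-1}$ will be called \emph{strict} if
\begin{equation}\label{eq:strict}
\langle e_i,x_j-x_i\rangle>0\qquad\text{for all }1\le i<j\le N.
\end{equation}
In this case $\langle e_1,x_N-x_0\rangle>0$, so $x_N\neq x_0$. The next statement is an elementary polygonal analogue of the realization theorem of \cite{DCL2019}.

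\begin{proposition}\label{prop:realize}
Let $\cP=(x_0,\dots,x_N)$ be a strict polygon in $\R^d$.
\begin{enumerate}
\item[(i).] There is a convex Lipschitz function $f$ with $\argmin f=\{x_N\}$ whose steepest descent curve $\gamma$ from $x_0$ is a parametrization of $\cP$.
\item[(ii).] There are $\mathcal C^\infty$ strongly convex functions $f_n$, minimized at $x_N$, whose steepest descent curves $\gamma_n$ from $x_0$ converge to $\gamma$ uniformly on $[0,+\infty)$.
\end{enumerate}
\end{proposition}

\noindent\textit{Proof.} (i). By \eqref{eq:strict} and convexity of the norm, there is $\alpha>0$ such that $\langle e_i,y-x_i\rangle\ge\alpha\|y-x_i\|>0$ for every $1\le i<N$ and every point $y$ of $\cP$ that comes after $x_i$. Set $h_N=\|\cdot-x_N\|$ and, for $i=N-1,\dots,1$,
\[
l_i(y)=h_{i+1}(x_i)-M_i\langle e_i,y-x_i\rangle,\qquad h_i=\max\{h_{i+1},l_i\},
\]
where $M_i\min\{\alpha,\|e_i\|\}>\mathrm{Lip}(h_{i+1})$. Then $l_i>h_{i+1}$ on $[x_{i-1},x_i)$, and $l_i<h_{i+1}$ at all points of $\cP$ after $x_i$. Consequently $f:=h_1$ coincides with $l_i$ near each interior point of the $i$-th edge ($i<N$), and with $h_N$ near each point of $(x_{N-1},x_N]$. Thus $x_N$ is the only minimizer of $f$, and inside the $i$-th edge $-\nabla f$ is a constant positive multiple of $e_i$. Running through the edges at the corresponding speeds, and then staying at $x_N$, we obtain the steepest descent curve.

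(ii). Let $f_n=f*\varrho_n+\frac1n\|\cdot-x_N\|^2$, where $\varrho_n\geq0$ is a smooth even mollifier supported in $\overline B(0,1/n)$. Since $f=h_N$ near $x_N$, we have $\nabla f_n(x_N)=0$ for large $n$. Both $\gamma$ and $\gamma_n$ stay in $B=\overline B(x_N,\|x_0-x_N\|)$, and convexity gives
\[
\tfrac12\tfrac d{dt}\|\gamma-\gamma_n\|^2\le f(\gamma_n)-f(\gamma)+f_n(\gamma)-f_n(\gamma_n)\le2\sup_B|f-f_n|\longrightarrow0 .
\]
Hence $\gamma_n\to\gamma$ uniformly up to the time when $\gamma$ reaches $x_N$. After that time $\|\gamma_n-\gamma\|=\|\gamma_n-x_N\|$ is nonincreasing. \hfill$\Box$

\bigskip

Conversely, proximal sequences produce strict polygons. Indeed, $-e_i/\tau\in\partial f(x_i)$, that is,
\begin{equation}\label{eq:prox}
\langle e_i,y-x_i\rangle\ge\tau\,\big(f(x_i)-f(y)\big)\qquad\text{for all }y\in\R^d,
\end{equation}
and $f(x_i)$ decreases strictly until the sequence reaches a minimizer, where it stops.

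\begin{proposition}\label{prop:poly}
$\Lambda_d$ is the supremum of $\ell(\cP)/\|x_0-x_N\|$ over all strict polygons in $\R^d$.
\end{proposition}

\noindent\textit{Proof.} Call this supremum $\Lambda$. Proposition~\ref{prop:realize}(i) gives $\Lambda\le\Lambda_d$. For the converse, let $f$ and $x$ be as in \eqref{eq:Lambda}, let $\bar x\in\argmin f$, and let $t>0$ be such that $\gamma_x(t)\notin\argmin f$. For small $\tau$ and $k=\lfloor t/\tau\rfloor$, the point $x_k$ is not a minimizer, by \eqref{eq:exp}. By \eqref{eq:prox}, the polygon $(x_0,\dots,x_k,\bar x)$ is strict, so its length is at most $\Lambda\|x-\bar x\|$. Length is lower semicontinuous under pointwise convergence, hence $\ell(\gamma_x|_{[0,t]})\le\Lambda\|x-\bar x\|$. Since $\gamma_x$ is continuous and stops when it meets $\argmin f$, we get $\Lambda_d\le\Lambda$. \hfill$\Box$

\begin{theorem}\label{thm:easy}
Estimate \eqref{eq:stab} holds, and its constant is optimal in the sense of Theorem~\ref{thm:slope}.
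\end{theorem}

\noindent\textit{Proof.} We treat the two assertions separately.

\begin{itemize}
\item \textit{The estimate.}
\end{itemize}

Note that $g(\bar x)$ is finite, since $s_g(\bar x)\le\varepsilon$. Adding $\delta\|\cdot-\bar x\|^2$ to $f$ does not decrease its slope, because $\langle p,y-\bar x\rangle\ge0$ for $p\in\partial f(y)$. Letting $\delta\to0$ at the end, we may assume that $f$ is strongly convex. A proximal sequence of $f$ starting at $x\in\overline B(\bar x,r)$ then stays in this ball and converges to $\bar x$.

Suppose first that $s_f(x)<+\infty$. Monotonicity of $\partial f$ gives $s_f(x_i)\le\|e_i\|/\tau\le s_f(x_{i-1})$. By \eqref{eq:prox} with $y=x_{i-1}$, we have $f(x_{i-1})-f(x_i)\ge s_f(x_i)\|e_i\|$. Therefore
\begin{align*}
g(x_{i-1})-g(x_i)&\le\big(s_f(x_{i-1})+\varepsilon\big)\|e_i\|\\
&\le f(x_{i-1})-f(x_i)+\varepsilon\|e_i\|+\tau s_f(x)\big(s_f(x_{i-1})-s_f(x_i)\big).
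\end{align*}
We sum over $i\le k$ and apply Proposition~\ref{prop:poly} to the strict polygon formed by the nonzero edges:
\[
g(x)-g(x_k)\le f(x)-f(\bar x)+\Lambda_d\,\varepsilon\,\|x-x_k\|+\tau s_f(x)^2 .
\]
Also $g(x_k)\le g(\bar x)+(s_f(x)+\varepsilon)\|x_k-\bar x\|$. Letting $k\to\infty$ and then $\tau\to0$ gives \eqref{eq:stab}.

For a general $x\in\dom f$ in the ball, we apply this to the points $(I+\tau\partial f)^{-1}(x)$. They have finite slope and value at most $f(x)$, and they tend to $x$ as $\tau\to0$. Lower semicontinuity of $g$ yields \eqref{eq:stab}. If $x\notin\dom f$ there is nothing to prove.

\begin{itemize}
\item \textit{Optimality.}
\end{itemize}

Let $0<\Lambda<\Lambda_d$. By Propositions~\ref{prop:realize}(ii) and~\ref{prop:poly}, there are a $\mathcal C^\infty$ strongly convex function $f$ with minimizer $\bar x$ and a point $x$ such that $\ell(\gamma_x)>\Lambda\|x-\bar x\|$. Let $L(y)$ be the length of the part of $\gamma_y$ outside $S=\{f\le f(\bar x)+\delta\}$, where $\delta>0$ is so small that $L(x)>\Lambda\|x-\bar x\|$. The flow crosses $\partial S$ transversally. Hence $L$ is continuous on $\R^d$ and smooth outside $S$, where $\langle\nabla L,\nabla f\rangle=\|\nabla f\|$. Moreover $L\ge\dist(\cdot,S)$.

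Choose a smooth function $\chi$ with $0\le\chi'\le1$, zero near $0$ and constant near $+\infty$, so that $h=\chi\circ L$ satisfies $h(x)>\Lambda\|x-\bar x\|$. Then $h$ is smooth and vanishes near $\bar x$, and $\nabla h$ has compact support. For small $t>0$ the function $g=f+th$ is strongly convex, and
\[
s_g=s_f+t\,\chi'(L)+O(t^2)\qquad\text{uniformly on }\R^d.
\]
Thus $|s_g-s_f|\le\varepsilon$ with $\varepsilon=t+O(t^2)$, while $g(x)-f(x)=t\,h(x)>\Lambda\,\varepsilon\,\|x-\bar x\|$ for small $t$. \hfill$\Box$

\section{The solid angle of a cone that contains its dual}\label{sec:cone}

Throughout this section $C$ is a closed convex cone and $T:=C^*\subset C$. We assume $T\ne\{0\}$, since otherwise $C=\R^d$. The hypothesis means that
\begin{equation}\label{eq:acute}
\langle a,b\rangle\ge0\qquad\text{for all }a,b\in T.
\end{equation}
In particular $T$ contains no line, so $C=T^*$ has nonempty interior and $\mu(C)=\mu(\into C)>0$.

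The idea is to consider the Gaussian measure of the set $C+e^{i\theta}C\subset\mathbb C^d$. It equals $\mu(C)^2$ for $\theta=\pi/2$ and tends to $\mu(C)$ as $\theta\to\pi$. For an orthant it equals $(\theta/2\pi)^d$. We shall prove, for a smooth approximation, that its quotient by $\theta^d$ is nonincreasing.

\subsection{A monotonicity formula}

Let $\{\nu_j\}_{j\ge1}$ be a dense sequence in the set of unit vectors of $T$, let $\kappa>0$, and put
\[
U(x)=\kappa\sum_{j\ge1}2^{-j}\,\max\{0,-\langle\nu_j,x\rangle\}^3 .
\]
This function is nonnegative, of class $\mathcal C^2$ and positively homogeneous of degree three, and
\begin{equation}\label{eq:U}
U(x)=0\iff x\in C,\qquad-\nabla U(x)\in T,\qquad\langle\nabla U(x),x\rangle=3U(x).
\end{equation}
For $\theta\in(0,\pi)$ we write $c=\cos\theta$ and $s=\sin\theta$, and we define
\begin{gather*}
H(x,y)=\tfrac12\|x\|^2+\tfrac12\|y\|^2+c\,\langle x,y\rangle+U(x)+U(y),\\
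Z(\theta)=\int_{\R^{2d}}e^{-H}\,dx\,dy,\qquad\Psi(\theta)=\Big(\frac{\sin\theta}{\theta}\Big)^dZ(\theta).
\end{gather*}
Fix $\theta$ and let $\E$ denote the expectation for the probability density $e^{-H}/Z(\theta)$. Let $(x_t,y_t)$ be the solution, starting at $(x,y)$, of the Hamiltonian system $s\dot x=-\nabla_yH$, $s\dot y=\nabla_xH$. Setting $a_t=-\nabla U(x_t)\in T$ and $b_t=-\nabla U(y_t)\in T$, the system reads
\begin{equation}\label{eq:flow}
a_t=x_t+c\,y_t-s\,\dot y_t,\qquad b_t=y_t+c\,x_t+s\,\dot x_t .
\end{equation}
The vector field is $\mathcal C^1$ and divergence free, and $H\ge\frac{1-|c|}2(\|x\|^2+\|y\|^2)$ is conserved. Hence the flow is defined for all $t\in\R$ and preserves $e^{-H}dx\,dy$. In other words, the process $(x_t,y_t)$ is stationary. Moreover $x_t$, $y_t$ and their first two time derivatives are bounded, uniformly in $t$, by a polynomial in $H(x,y)$. This justifies all exchanges of $\E$ with time derivatives and integrals below.

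We introduce
\[
\eta=\int_0^\theta\big(\sin(\theta-r)\,x_r-\sin r\,y_r\big)\,dr,\qquad R(\tau)=\E\langle a_\tau,b_0\rangle,
\]
and, with the abbreviation $\sigma=\theta-\tau$,
\[
\phi_0(\tau)=\sin\sigma-\sigma\cos\sigma=\int_0^\sigma r\sin r\,dr,\qquad\tau\in[0,\theta].
\]
Clearly $\phi_0\ge0$, and $R\ge0$ by \eqref{eq:acute}.

\begin{lemma}[monotonicity formula]\label{lem:mono}
For every $\theta\in(0,\pi)$,
\begin{equation}\label{eq:mono}
-\theta s^2\,(\log\Psi)'(\theta)\,=\,\E\|\eta\|^2+\int_0^\theta\phi_0(\tau)R(\tau)\,d\tau+6s\,\phi_0(0)\,\E\,U(x).
\end{equation}
In particular, $\Psi$ is nonincreasing on $(0,\pi)$.
\end{lemma}

\noindent\textit{Proof.} Put $q=\E\langle x,y\rangle$. Since $(\log Z)'=sq$, the left-hand side of \eqref{eq:mono} equals
\begin{equation}\label{eq:lhs}
s\,\big[(s-\theta c)\,d-\theta s^2q\big].
\end{equation}
We compute the right-hand side by means of the $\mathcal C^2$ correlation functions
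\[
P(\tau)=\E\langle x_\tau,x_0\rangle+\E\langle y_\tau,y_0\rangle,\qquad Q(\tau)=\E\langle y_\tau,x_0\rangle .
\]

\begin{itemize}
\item \textit{Step 1}: values at $\tau=0$.
\end{itemize}

Integration by parts in $\R^{2d}$ gives $\E\langle\nabla_xH,x\rangle=\E\langle\nabla_yH,y\rangle=d$. Using \eqref{eq:U} and the symmetry of $H$, we obtain
\begin{equation}\label{eq:zero}
Q(0)=q,\qquad sQ'(0)=d,\qquad P(0)=2d-2cq-6\,\E\,U(x).
\end{equation}

\begin{itemize}
\item \textit{Step 2}: the integral of $R$.
\end{itemize}

Let $\mathcal L=c-s\frac d{d\tau}$. By stationarity, a correlation between the times $\tau$ and $r$ depends only on $\tau-r$, so that $\partial_r$ acts on it as $-\partial_\tau$. Expanding $\langle a_\tau,b_0\rangle$ by \eqref{eq:flow}, we find
\[
R(\tau)=Q(-\tau)+\mathcal LP(\tau)+\mathcal L^2Q(\tau).
\]
For $\mathcal C^1$ functions $\phi$ and $F$ with $\phi(\theta)=0$ we have
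\[
\int_0^\theta\phi\,\mathcal LF\,d\tau=\int_0^\theta(c\phi+s\phi')F\,d\tau+s\,\phi(0)F(0).
\]
Accordingly, we set $\phi_1=c\phi_0+s\phi_0'$ and $\phi_2=c\phi_1+s\phi_1'$. From $\phi_0'=-\sigma\sin\sigma$ and $\cos\tau=c\cos\sigma+s\sin\sigma$ we get successively
\[
\phi_1=c\sin\sigma-\sigma\cos\tau,\qquad\phi_1'=s\sin\sigma+\sigma\sin\tau,\qquad\phi_2=\sin\sigma-\sigma\cos(\theta+\tau).
\]
Since $\phi_0(\theta)=\phi_1(\theta)=0$, it follows that
\begin{equation}\label{eq:intR}
\int_0^\theta\phi_0R\,d\tau=J+s\,\phi_0(0)\big[P(0)+cQ(0)-sQ'(0)\big]+s\,\phi_1(0)\,Q(0),
\end{equation}
where
\[
J=\int_0^\theta\big[\phi_0(\tau)Q(-\tau)+\phi_1(\tau)P(\tau)+\phi_2(\tau)Q(\tau)\big]\,d\tau .
\]

\begin{itemize}
\item \textit{Step 3}: $J=-\E\|\eta\|^2$.
\end{itemize}

We expand the square. In the term quadratic in $x$ we substitute $(r,r')\mapsto(\theta-r,\theta-r')$ and use that $\tau\mapsto\E\langle x_\tau,x_0\rangle$ is even. This gives
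\[
\E\|\eta\|^2=\int_0^\theta\!\!\int_0^\theta\big[\sin r\sin r'\,P(r'-r)-2\sin(\theta-r)\sin r'\,Q(r'-r)\big]\,dr\,dr'.
\]
We integrate along the lines $r'-r=\pm\tau$, for $\tau\in[0,\theta]$. The coefficients of $P(\tau)$, $Q(\tau)$ and $Q(-\tau)$ are, in this order,
\begin{align}
2\int_0^\sigma\sin r\,\sin(r+\tau)\,dr&=\sigma\cos\tau-c\sin\sigma=-\phi_1(\tau),\nonumber\\
-2\int_0^\sigma\sin(\theta-r)\sin(r+\tau)\,dr&=\sigma\cos(\theta+\tau)-\sin\sigma=-\phi_2(\tau),\nonumber\\
-2\int_0^\sigma\sin(\sigma-r)\sin r\,dr&=\sigma\cos\sigma-\sin\sigma=-\phi_0(\tau).\label{eq:conv}
\end{align}
This proves the claim of Step 3.

\smallskip

Finally, $\phi_0(0)=s-\theta c$ and $\phi_1(0)=cs-\theta$. Inserting \eqref{eq:zero} into \eqref{eq:intR}, we obtain
\begin{align*}
\E\|\eta\|^2+\int_0^\theta\phi_0R\,d\tau&=s(s-\theta c)\big(d-cq-6\,\E\,U(x)\big)+s(cs-\theta)\,q\\
&=s\big[(s-\theta c)\,d-\theta s^2q\big]-6s\,\phi_0(0)\,\E\,U(x).
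\end{align*}
In view of \eqref{eq:lhs}, this is \eqref{eq:mono}. \hfill$\Box$

\subsection{The inequality and the case of equality}

To identify the extremal cones, we show that the right-hand side of \eqref{eq:mono} controls the continuous function
\[
D(x,y)=\dist\big(x-\Pi_T(x-y),\,T\big).
\]

\begin{lemma}\label{lem:defect}
There is an absolute constant $c_1$ such that $\E\,D(x,y)^2\le-c_1(\log\Psi)'(\theta)$ for all $\kappa>0$ and all $\theta\in[\frac\pi2,\frac{2\pi}3]$.
\end{lemma}

\noindent\textit{Proof.} Let $m_r=\sin(\theta-r)\,x_r-\sin r\,y_r$ be the integrand of $\eta$. By \eqref{eq:flow},
\[
\frac d{dr}\big(s\sin r\,x_r\big)=m_r+\sin r\,b_r,\qquad\frac d{dr}\big(s\sin(\theta-r)\,y_r\big)=m_r-\sin(\theta-r)\,a_r .
\]
We integrate the first identity on $[0,t]$ and the second on $[t,\theta]$, and we add:
\begin{equation}\label{eq:window}
s\big(\sin t\,x_t-\sin(\theta-t)\,y_t\big)=\eta+\int_0^t\sin r\,b_r\,dr-\int_t^\theta\sin(\theta-r)\,a_r\,dr .
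\end{equation}
Put $h=\theta/2$ and $\omega=s\sin h$. For $t=h$, \eqref{eq:window} reads $x_h-y_h=u-v+\eta/\omega$, where
\[
u=\frac1\omega\int_0^h\sin r\,b_r\,dr\in T,\qquad v=\frac1\omega\int_h^\theta\sin(\theta-r)\,a_r\,dr\in T .
\]
Since $R\ge0$, formula \eqref{eq:conv} yields
\begin{equation}\label{eq:uv}
\omega^2\,\E\langle u,v\rangle\le\iint_{0\le r\le r'\le\theta}\sin r\,\sin(\theta-r')\,R(r'-r)\,dr\,dr'=\frac12\int_0^\theta\phi_0R\,d\tau .
\end{equation}
Next we apply \eqref{eq:window}, with $t=\theta$, to the shifted trajectory $(x_{r-h},y_{r-h})$. We get $s^2x_h=\eta'+\int_{-h}^h\sin(r+h)\,b_r\,dr$, where $\eta'$ has the same law as $\eta$. As $s^2/\omega=2\cos h$, this gives
\[
x_h-u-\frac{\eta'}{s^2}=\frac1{s^2}\int_{-h}^h\sin(h-|r|)\,b_r\,dr\ \in\ T .
\]
The point $p=\Pi_T(u-v)$ satisfies $\langle u-v-p,u-p\rangle\le0$. Hence $\|u-p\|^2\le\langle v,u-p\rangle\le\langle u,v\rangle$ by \eqref{eq:acute}. Since $\Pi_T$ is nonexpansive, we conclude that
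\[
D(x_h,y_h)\le\frac{\|\eta'\|}{s^2}+\|u-\Pi_T(x_h-y_h)\|\le\frac{\|\eta'\|}{s^2}+\frac{\|\eta\|}\omega+\langle u,v\rangle^{1/2}.
\]
We square and take expectations. The result follows from stationarity, \eqref{eq:uv} and \eqref{eq:mono}, because $s\geq\omega\ge\frac12$ in the given range of $\theta$. \hfill$\Box$

\bigskip

\noindent\textit{Proof of Theorem~\ref{thm:cone}.} The quadratic part of $H$ is $\frac12\|sx\|^2+\frac12\|y+cx\|^2$. The substitution $z=sx$, $z'=y+cx$ therefore gives
\[
\Psi(\theta)=\Big(\frac{2\pi}\theta\Big)^d\iint\exp\Big(-U\Big(\frac zs\Big)-U\Big(\frac{sz'-cz}s\Big)\Big)\,d\mu(z)\,d\mu(z').
\]
If $z\in\into C$ and $z'\in\R^d$, the integrand equals $1$ for all $\theta$ close to $\pi$. By Fatou's lemma, $\liminf_{\theta\to\pi}\Psi(\theta)\ge2^d\mu(C)$. Lemma~\ref{lem:mono} now yields
\begin{equation}\label{eq:chain}
4^d\Big(\int e^{-U}d\mu\Big)^2=\Psi\Big(\frac\pi2\Big)\,\ge\,\Psi\Big(\frac{2\pi}3\Big)\,\ge\,2^d\mu(C).
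\end{equation}
As $\kappa\to+\infty$, the left-hand side tends to $4^d\mu(C)^2$. Since $\mu(C)>0$, we obtain $\mu(C)\ge2^{-d}$.

Orthants give equality. Conversely, assume that $\mu(C)=2^{-d}$. By \eqref{eq:chain}, the integral of $-(\log\Psi)'$ over $[\frac\pi2,\frac{2\pi}3]$ tends to $0$ as $\kappa\to+\infty$. For $\theta$ in this interval we have $Z(\theta)\le(2\pi/s)^d\le(4\pi)^d$, and $H\le\|x\|^2+\|y\|^2$ on $C\times C$. Thus Lemma~\ref{lem:defect} gives
\[
(4\pi)^{-d}\int_{C\times C}D(x,y)^2\,e^{-\|x\|^2-\|y\|^2}dx\,dy\,\le\,-c_1(\log\Psi)'(\theta).
\]
The left-hand side depends neither on $\theta$ nor on $\kappa$, so it is zero. Since $D$ is continuous and $C$ is the closure of its interior,
\begin{equation}\label{eq:lattice}
x-\Pi_T(x-y)\in T\qquad\text{for all }x,y\in C .
\end{equation}
Taking $y=x$ shows that $C=T$. Let now $x$ and $y$ generate two different extreme rays of $T$. Moreau's decomposition gives $x-y=u-v$ with $u=\Pi_T(x-y)$, $v\in T^*=T$ and $\langle u,v\rangle=0$. By \eqref{eq:lattice}, the vector $w=x-u=y-v$ belongs to $T$. Since $x=u+w$ and $y=v+w$, it lies on both extreme rays, so $w=0$ and $\langle x,y\rangle=0$.

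The extreme rays of $T$ are therefore pairwise orthogonal. They generate $T$, which contains no line and has nonempty interior. Hence $C=T$ is an orthant. \hfill$\Box$

\section{From solid angles to length estimates}\label{sec:length}

\subsection{Control by the mean width}

Theorem~\ref{thm:cone} enters only through the following lemma.

\begin{lemma}\label{lem:gain}
Let $F\subset\R^d$ be nonempty and bounded, and let $p\in\R^d$ satisfy $\langle y-p,y'-p\rangle\ge0$ for all $y,y'\in F$. Let $T$ be the closed convex cone generated by $F-p$. Then there is $\zeta\in\R^d$ such that
\begin{enumerate}
\item[(i).] $V_1(F\cup\{p,q\})\ge V_1(F\cup\{p\})+\langle\zeta,p-q\rangle$ for all $q\in\R^d$;
\item[(ii).] $\langle\zeta,v\rangle\ge2^{1-d}\|v\|$ for all $v\in T$.
\end{enumerate}
\end{lemma}

\noindent\textit{Proof.} The cone $C=T^*$ satisfies $C^*=T\subset C$. Set $\zeta=\sqrt{2\pi}\int_Cz\,d\mu(z)$. For $z\in C$, the supremum of $\langle-z,\cdot\rangle$ over $F\cup\{p\}$ is attained at $p$, so adding the point $q$ increases it by at least $\langle z,p-q\rangle$. For $z\notin C$ the supremum does not decrease. Assertion (i) follows from \eqref{eq:V1} and the symmetry of $\mu$.

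Let $v\in T$ be a unit vector and let $w\perp v$. Since $v\in C\cap C^*$, the set $\{t\in\R:w+tv\in C\}$ is either empty or a half-line $[t_0,+\infty)$ with $t_0\ge0$. A standard Gaussian variable conditioned to such a half-line has mean at least $\sqrt{2/\pi}$. By Fubini's theorem and Theorem~\ref{thm:cone}, $\langle\zeta,v\rangle\ge2\mu(C)\ge2^{1-d}$. \hfill$\Box$

\bigskip

We first treat sequences. In the spirit of \cite{DDDL2015}, we use an auxiliary point on each step.

\begin{proposition}\label{prop:seq}
Every self-contracted sequence $x_0,\dots,x_N$ in $\R^d$ has length at most $7\cdot2^{d-1}\,V_1(\{x_0,\dots,x_N\})$.
\end{proposition}

\noindent\textit{Proof.} Write $F_i=\{x_i,\dots,x_N\}$. Fix $i\ge1$, and put $\delta=\|x_i-x_{i-1}\|$ and $p=\frac67x_{i-1}+\frac17x_i$. For $i\le j\le l$ we have
\[
\|x_l-p\|^2=\tfrac67\|x_l-x_{i-1}\|^2+\tfrac17\|x_l-x_i\|^2-\tfrac6{49}\delta^2\ge\|x_l-x_j\|^2-\tfrac6{49}\delta^2 .
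\]
The point $x_j$ is at least as close to $x_i$ as to $x_{i-1}$, so $\|x_j-p\|\ge\frac5{14}\delta$. Since $\frac{25}{196}\ge\frac6{49}$,
\[
2\langle x_j-p,x_l-p\rangle=\|x_j-p\|^2+\|x_l-p\|^2-\|x_l-x_j\|^2\ge0 .
\]
We apply Lemma~\ref{lem:gain} with $F=F_i$ and $q=x_{i-1}$. The vector $p-q=\frac16(x_i-p)$ belongs to $T$ and has norm $\delta/7$, and $p$ lies in the convex hull of $F_{i-1}$. Hence $V_1(F_{i-1})\ge V_1(F_i)+2^{1-d}\delta/7$. Summing over $i$ completes the proof. \hfill$\Box$

\begin{proposition}\label{prop:cont}
A continuous self-contracted curve $\gamma$ in $\R^d$ with bounded image $\Gamma$ satisfies $\ell(\gamma)\le2^{d-1}V_1(\Gamma)$.
\end{proposition}

\noindent\textit{Proof.} We may assume that $\gamma$ is defined on a compact interval. Its length $L$ is finite by Proposition~\ref{prop:seq}, so we may parametrize it by arc length on $[0,L]$. The function $W(t)=V_1(\gamma([t,L]))$ is nonincreasing. For a.e. $t\in(0,L)$, both $W$ and $\gamma$ are differentiable at $t$ and $\|\dot\gamma(t)\|=1$.

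Fix such a $t$ and let $p=\gamma(t)$ and $F=\gamma([t,L])$. If $y=\gamma(r)$ and $y'=\gamma(r')$ with $t\le r\le r'$, then $\|y-y'\|\le\|p-y'\|$, and therefore $\langle y-p,y'-p\rangle\ge0$. Lemma~\ref{lem:gain} applies and gives
\[
W(t-h)-W(t)\ge\langle\zeta,\gamma(t)-\gamma(t-h)\rangle\qquad\text{for }0<h<t.
\]
The vector $\dot\gamma(t)$ is also the right derivative of $\gamma$, so it belongs to $T$. Thus $-W'(t)\ge\langle\zeta,\dot\gamma(t)\rangle\ge2^{1-d}$. Integrating, we get $2^{1-d}L\le W(0)-W(L)=V_1(\Gamma)$. \hfill$\Box$

\subsection{Control by the diameter}

The unit ball has $V_1$ of order $\sqrt d$, so the above results only give $\ell(\gamma)=O(\sqrt d\,2^d)\diam\Gamma$. To remove the factor $\sqrt d$, we show that once the tail of a sequence spreads in $k$ directions, the preceding terms can hardly move in these directions. The next lemma turns this into a gain of $2^{-k}$.

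\begin{lemma}[unfolding]\label{lem:unfold}
Let $x_0,\dots,x_N$ be a self-contracted sequence in $\R^d$, with set of values $F$. Let $E$ be a subspace of dimension $k\ge1$ and let $M$ be the length of $\Pi_Ex_0,\dots,\Pi_Ex_N$. Then the length of $x_0,\dots,x_N$ is at most $7\cdot2^{d-k}\,(V_1(F)+M)$.
\end{lemma}

\noindent\textit{Proof.} Let $t_i$ be the length of $\Pi_Ex_0,\dots,\Pi_Ex_i$, and put $\tilde x_i=(\Pi_{E^\perp}x_i,t_i)\in E^\perp\times\R$. The sequences $\{x_i\}_i$ and $\{\tilde x_i\}_i$ have the same length. For $i\le j\le l$, the Cauchy--Schwarz inequality gives
\begin{align*}
\|\Pi_E(x_l-x_i)\|^2-\|\Pi_E(x_l-x_j)\|^2&\le(t_j-t_i)^2+2(t_j-t_i)(t_l-t_j)\\
&=(t_l-t_i)^2-(t_l-t_j)^2 .
\end{align*}
Hence $\{\tilde x_i\}_i$ is self-contracted. It lies in $\Pi_{E^\perp}F\times[0,M]$, and the value of $V_1$ on this set is at most $V_1(F)+M$. We conclude by Proposition~\ref{prop:seq} in dimension $d-k+1$. \hfill$\Box$

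\begin{proposition}\label{prop:diam}
There is an absolute constant $c_0$ such that every self-contracted sequence $x_0,\dots,x_N$ in $\R^d$ of diameter at most $1$ has length at most $c_0\,2^d$.
\end{proposition}

\noindent\textit{Proof.} We may assume that $x_N=0$. Let $F_i=\{x_i,\dots,x_N\}$ and consider the Kolmogorov widths
\[
\delta_k(i)=\min_{\dim E=k}\ \max_{y\in F_i}\,\dist(y,E)\in[0,1],\qquad0\le k\le d,
\]
where $E$ runs over linear subspaces. They are nonincreasing in $k$ and in $i$.

\medskip

\textit{Claim 1.} $V_1(F_i)\le2\sqrt{2\pi}\,\sum_{j=0}^{d-1}\sqrt{2j+1}\;\delta_j(i)$.

\smallskip

Let $E_j$ attain the minimum in $\delta_j(i)$. Each $y\in F_i$ is the sum of the vectors $\Pi_{E_{j+1}}y-\Pi_{E_j}y$, $0\le j<d$. The $j$-th one has norm at most $2\delta_j(i)$ and lies in $E_j+E_{j+1}$, a space of dimension at most $2j+1$. By \eqref{eq:V1}, a ball of radius $\rho$ and dimension $m$ has $V_1\le\sqrt{2\pi m}\,\rho$. The claim follows.

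\medskip

\textit{Claim 2.} If $1\le k\le d$ and $\delta_{k-1}(i)\ge k^{-2}$, then for some subspace $E$ of dimension $k$ the sequence $\Pi_Ex_0,\dots,\Pi_Ex_i$ has length at most $k^3$.

\smallskip

Choose $b_1,\dots,b_k\in F_i$ spanning a parallelepiped of maximal $k$-volume. This volume is positive; let $E$ be their span. By maximality, each $b_j$ is at distance at least $\delta_{k-1}(i)$ from the span of the others. The dual basis of $E$ therefore consists of vectors of norm at most $k^2$, and
\[
\|\Pi_Ev\|\le k^2\sum_{j=1}^k|\langle b_j,v\rangle|\qquad\text{for all }v\in\R^d .
\]
Now $2\langle b_j,x_l\rangle=\|x_l\|^2-\|x_l-b_j\|^2+\|b_j\|^2$. For $l\le i$, both $\|x_l\|^2$ and $\|x_l-b_j\|^2$ are nonincreasing in $l$ and lie in $[0,1]$. Thus $l\mapsto\langle b_j,x_l\rangle$ has total variation at most $1$ on $\{0,\dots,i\}$, which proves the claim.

\medskip

Let $k(i)$ be the largest $k\in\{1,\dots,d\}$ with $\delta_{k-1}(i)\ge k^{-2}$, and let $k(i)=0$ if there is none. This function is nonincreasing, so each set $I_k=\{i:k(i)=k\}$ is a block of consecutive indices. For $i\in I_k$ we have $\delta_j(i)<(j+1)^{-2}$ whenever $k\le j<d$. By Claim 1, $V_1(F_i)\le c_2(k+1)^{3/2}$ with an absolute constant $c_2$.

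Suppose that $k\ge1$ and $I_k\neq\emptyset$. We use this bound at the first index of $I_k$, and Claim 2 at the last one. By Lemma~\ref{lem:unfold}, the length of $\{x_i\}_{i\in I_k}$ is at most
\[
7\cdot2^{d-k}\big(c_2(k+1)^{3/2}+k^3\big).
\]
The same bound holds for $k=0$, by Proposition~\ref{prop:seq}. There are at most $d$ steps between different blocks, each of length at most $1$. Summing over $k$ gives the result. \hfill$\Box$

\subsection{Doubling the length with one more dimension}

Let $e\ne0$. A polygon from $0$ to $e$ will be called \emph{$\varepsilon$-thin} if each of its vertices, except the first one, has the form $te+z$ with $0<t\le1$, $z\perp e$ and $\|z\|\le\varepsilon t\|e\|$.

\begin{lemma}\label{lem:planar}
Let $e\in\R^2\setminus\{0\}$ and $\lambda<2$. There is $\alpha>0$ such that, for every $\varepsilon>0$, some $\varepsilon$-thin strict polygon from $0$ to $e$ in $\R^2$ has length at least $\lambda\|e\|$ and satisfies $\langle u,e\rangle\ge\alpha\|e\|$ for each of its unit edge directions $u$.
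\end{lemma}

\noindent\textit{Proof.} Fix $n\ge2$ and $\delta=\pi/(2n+2)$. For $1\le k\le n$, let $S$ be a closed sector of opening $k\delta<\pi/2$ which has $e$ on one of its boundary rays. We say that $\rho>0$ is \emph{$k$-admissible} if there is a finite set $\cD$ of unit vectors such that:
\begin{enumerate}
\item[(a).] $\langle u,a\rangle>0$ for all $u\in\cD$ and all $a\in S\setminus\{0\}$;
\item[(b).] for every $\varepsilon>0$ there is an $\varepsilon$-thin strict polygon from $0$ to $e$, of length at least $\rho\|e\|$, whose edge directions belong to $\cD$.
\end{enumerate}
All pairs $(S,e)$ with a given $k$ are similar, so this notion does not depend on the pair. The segment $[0,e]$ shows that $1$ is $n$-admissible.

Let $1\le k<n$ and let $\rho$ be $(k+1)$-admissible. Enlarge $S$ by the angle $\delta$, on the side of $e$, to a sector $S'$. Write $e=v+w$ with $v$ and $w$ on the two boundary rays of $S'$. The law of sines gives
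\[
\frac{\|v\|+\|w\|}{\|e\|}=\frac{\sin k\delta+\sin\delta}{\sin(k+1)\delta}=\frac{\cos\frac{(k-1)\delta}2}{\cos\frac{(k+1)\delta}2}=:\rho_k .
\]
Let $\cD_v$ and $\cD_w$ be sets of directions for $(S',v)$ and $(S',w)$, and put $\cD=\cD_v\cup\cD_w\cup\{e/\|e\|\}$. This set satisfies (a) on $S'$, hence on $S$. Choose polygons $\cP_v$ and $\cP_w$ as in (b), so thin that
\begin{equation}\label{eq:vertices}
\langle u,y\rangle>0\quad\text{for all }u\in\cD\text{ and all noninitial vertices }y\text{ of }\cP_v\text{ and }\cP_w .
\end{equation}
Fix $\beta\in(0,1)$. For $m\geq1$, we form a polygon from $0$ to $e$ out of $2m+1$ consecutive blocks. The first block is the segment $[0,\beta e]$. The others are alternately translates of $\frac{1-\beta}m\cP_v$ and $\frac{1-\beta}m\cP_w$.

This polygon is strict. Indeed, consider an edge with direction $u$ and endpoint $p$, and a later vertex $y$. If $y$ is in the same block as the edge, then $\langle u,y-p\rangle>0$ because the block is strict. Otherwise, let $p'$ be the last vertex of that block. Then $\langle u,p'-p\rangle\ge0$. Moreover $y-p'$ is a nonempty sum of positive multiples of vertices as in \eqref{eq:vertices}, so $\langle u,y-p'\rangle>0$.

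By (a), $\langle e,\cdot\rangle$ increases along the polygon. Its noninitial vertices are therefore of the form $te+z$ with $\beta\le t\le1$, $z\perp e$ and $\|z\|=O(1/m)$. Given $\varepsilon>0$, the polygon is thus $\varepsilon$-thin for large $m$. We have shown that $(1-\beta)\rho_k\,\rho$ is $k$-admissible.

By downward induction, every positive number smaller than
\[
\rho_1\cdots\rho_{n-1}=\frac{\cos\frac\delta2}{\cos\frac{(n-1)\delta}2\,\cos\frac{n\delta}2}
\]
is $1$-admissible. This product tends to $1/\cos^2\frac\pi4=2$ as $n\to\infty$. We take $n$ large and let $\alpha$ be the minimum of $\langle u,e\rangle/\|e\|$ over the corresponding set $\cD$. \hfill$\Box$

\begin{proposition}[doubling]\label{prop:double}
Let $\cP$ be a strict polygon in $\R^d\subset\R^{d+1}$ and let $\lambda<2$. There are strict polygons in $\R^{d+1}$, arbitrarily close to $\cP$ in the Hausdorff distance, with the same endpoints as $\cP$ and length at least $\lambda\,\ell(\cP)$.
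\end{proposition}

\noindent\textit{Proof.} Let $\cP=(x_0,\dots,x_N)$ and let $\nu$ be a unit vector orthogonal to $\R^d$. For each $i$, we apply Lemma~\ref{lem:planar} to $e_i$ in the plane spanned by $e_i$ and $\nu$, and we replace the $i$-th edge by a translate of the resulting $\varepsilon$-thin polygon. The constant $\alpha$ can be taken independent of $i$ and $\varepsilon$. Only strictness between different blocks needs to be checked.

Consider an edge of the $i$-th block, with direction $u$ and endpoint $p$, and a noninitial vertex $y$ of the $j$-th block, $j>i$. We have $y=(1-t)x_{j-1}+tx_j+z$ with $0<t\le1$, $z\in\R\nu$ and $\|z\|\le\varepsilon t\|e_j\|$. The projection of $u$ onto $\R^d$ is $\alpha'e_i/\|e_i\|$ with $\alpha'\ge\alpha$. Since $\langle u,x_i-p\rangle\ge0$ and $\langle e_i,x_{j-1}-x_i\rangle\ge0$, we obtain
\[
\langle u,y-p\rangle\,\ge\,\langle u,y-x_i\rangle\,\ge\,t\,\Big(\alpha\,\frac{\langle e_i,x_j-x_i\rangle}{\|e_i\|}-\varepsilon\|e_j\|\Big).
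\]
By \eqref{eq:strict}, this is positive for all $i<j$ once $\varepsilon$ is small enough. \hfill$\Box$

\section{Main results, final comments and perspectives}\label{sec:final}

Theorem~\ref{thm:cone} was proved in Section~\ref{sec:cone}. It remains to assemble the proofs of the other two results.

\bigskip

\noindent\textit{Proof of Theorem~\ref{thm:length}.} Assertion (i) is Proposition~\ref{prop:cont}. Assertion (ii) follows by rescaling and applying Proposition~\ref{prop:diam} to the sequences $\gamma(t_0),\dots,\gamma(t_N)$ with $t_0<\dots<t_N$.

For the last assertion, we start from the segment $[0,1]\subset\R$ and apply Proposition~\ref{prop:double} $d-1$ times. Given $\varepsilon>0$, this produces a strict polygon in $\R^d$ of length greater than $2^{d-1}-\varepsilon$, so close to the segment that its value of $V_1$ is less than $1+\varepsilon$. The length is lower semicontinuous and $V_1$ is continuous under uniform convergence. By Proposition~\ref{prop:realize}(ii), the same two inequalities therefore hold for a steepest descent curve of a $\mathcal C^\infty$ strongly convex function. \hfill$\Box$

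\bigskip

\noindent\textit{Proof of Theorem~\ref{thm:slope}.} Estimate \eqref{eq:stab} and its optimality are given by Theorem~\ref{thm:easy}. Clearly $\Lambda_1=1$, and Propositions~\ref{prop:poly} and~\ref{prop:double} yield $\Lambda_{d+1}\ge2\Lambda_d$. On the other hand, $\gamma_x$ stays in a ball of radius $\dist(x,\argmin f)$, so $\Lambda_d\le2c_0\,2^d$ by Theorem~\ref{thm:length}(ii). The sequence $\{2^{-d}\Lambda_d\}_d$ is thus nondecreasing and bounded, and its first term is $\frac12$. \hfill$\Box$

\begin{remark}[two-sided estimate]
Assume, in Theorem~\ref{thm:slope}, that also $s_f\le s_g+\varepsilon$ on $\overline B(\bar x,r)$. Take $p\in\partial g(\bar x)$ with $\|p\|\le\varepsilon$. The function $\tilde g=g-\langle p,\cdot\rangle$ is minimized at $\bar x$, and $s_f\le s_{\tilde g}+2\varepsilon$ on the ball. Applying \eqref{eq:stab} to the pair $(\tilde g,f)$, we get
\[
f(x)-f(\bar x)\le g(x)-g(\bar x)+(2\Lambda_d+1)\,\varepsilon\,\|x-\bar x\|\qquad\text{for all }x\in\overline B(\bar x,r).
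\]
Here $g$ need not be bounded from below.
\end{remark}

\begin{remark}[algorithms]
Theorem~\ref{thm:length}(ii) requires no continuity. It therefore bounds by $c_02^d$ times the diameter the total length of every bounded self-contracted sequence. This covers proximal sequences, as well as gradient descent with step at most $1/L$ for a convex function with $L$-Lipschitz gradient, see \cite{DDDL2015,GBR2021}.
\end{remark}

\textit{Open problems:} Our argument proves that the limit $\lambda_\infty$ exists, but does not give its value. We also do not know the best constant in Proposition~\ref{prop:seq}, where the factor $7$ comes from a rough treatment of the jumps. Finally, the proof of Theorem~\ref{thm:cone} uses the right angle in an essential way, through the sign of $R$. It would be interesting to know whether a variant of \eqref{eq:mono} gives information on the spherical Blaschke--Lebesgue problem for widths other than $\pi/2$.

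\end{document}
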